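# No internal modes and no threshold resonances for NLS ground states at and above the mass-critical power

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $d\ge2$, and let $p\ge 1+4/d$ be energy-subcritical. We prove that the focusing nonlinear Schrödinger equation, linearized at its ground state, has no internal modes, no threshold eigenvalues and no threshold resonances. The lower bound on $p$ is sharp. The proof uses integral identities, closed by Hardy inequalities generated by the soliton itself. It uses no numerical computation.

## 1. Introduction

Throughout,
$$d\ge2,\qquad p\ge 1+\tfrac4d,\qquad (d-2)(p-1)<4. \tag{1.1}$$
Let $Q$ be the positive radial $H^1$ solution of $-\Delta Q+Q=Q^p$ on $\mathbb R^d$. Linearizing $i\psi_t+\Delta\psi+|\psi|^{p-1}\psi=0$ at $e^{it}Q$ gives
$$\mathcal L=\begin{pmatrix}0&L_-\\-L_+&0\end{pmatrix},\qquad L_-=-\Delta+1-Q^{p-1},\qquad L_+=-\Delta+1-pQ^{p-1}.$$
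The essential spectrum of $\mathcal L$ is $\{i\lambda:\lambda\in\mathbb R,\ |\lambda|\ge1\}$. Eigenvalues $i\lambda$ with $0<|\lambda|<1$ are called *internal modes*.

Chang, Gustafson, Nakanishi and Tsai [CGNT, questions (i) and (ii)] asked how many internal modes there are, and whether $\pm i$ can be eigenvalues or resonances. Conditions of this kind are standard hypotheses in dispersive estimates for $e^{t\mathcal L}$ and in the construction of stable manifolds [ES, S].

### Previous results

- In dimension one, where $Q$ is explicit, absence is known for $p\ge5$ [Pe, KS].
- For $d=p=3$, absence follows from the *gap property*: $L_\pm$ have no eigenvalue in $(0,1]$ and no resonance at $1$. Costin, Huang and Schlag [CHS] proved this for radial functions, and D. Li and Yang [LY] in general. Demanet and Schlag [DS] found numerically that for $d=3$ the gap property holds for $2.83\lesssim p\le3$ and fails below that range. Numerically assisted results for particular equations appear in [MS, AS].
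- For $p=1+4/d$, Z. Li [Li] characterized the spectrum for $d\le10$. In these dimensions the Merle–Raphaël virial property has been verified with numerical assistance [FMR, YRZ].
- Kim [K] recently excluded eigenvalues $i\lambda$ with $|\lambda|>1$ for all $d$ and all energy-subcritical $p$, following the one-dimensional work [CGP]. As noted in [K], that theorem does not address internal modes or threshold resonances.

### New results

**Theorem 1.** *Assume (1.1) and let $0<\lambda\le1$. Let $u,v$ be bounded solutions of*
$$L_+u=\lambda v,\qquad L_-v=\lambda u\qquad\text{on }\mathbb R^d. \tag{1.2}$$
*If $d\ge3$, assume also that $u,v\to0$ at infinity. Then $u=v=0$.*

System (1.2) says that $\mathcal L(u,iv)=i\lambda(u,iv)$. The hypotheses cover $L^2$ eigenfunctions and threshold resonances, including s-wave and p-wave resonances for $d=2$. So Theorem 1 answers both questions of [CGNT] in the whole range (1.1). The bound $p\ge1+4/d$ is sharp, because an internal mode exists for $p$ slightly below $1+4/d$ [CGNT, §2.3].

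The eigenvalues of $\mathcal L$ are real or purely imaginary. There is one nonzero real pair $\pm e_0$ if $p>1+4/d$, and none if $p=1+4/d$ [CGNT, §2.2]. Combining this with Theorem 1 and Kim's theorem gives the full spectrum.

**Corollary.** *Under (1.1), the point spectrum of $\mathcal L$ is $\{0\}$ if $p=1+4/d$, and $\{0,\pm e_0\}$ otherwise. The thresholds $\pm i$ are not resonances.*

We also determine how much of the scalar gap property holds in general.

**Theorem 2.** *Assume (1.1). Then $L_-$ has no eigenvalue in $(0,1]$ and no resonance at $1$. The same holds for $L_+$ in every non-radial sector. On radial functions, $L_+$ has at most one such eigenvalue or resonance.*

The proofs of Theorems 1 and 2 do not depend on [K].

### Method

Fanelli, Krejčiřík and Vega [FKV] exclude eigenvalues by multiplier identities whose bad terms are absorbed by a Hardy inequality. Their key observation is that when the classical Hardy inequality is unavailable, the background magnetic field supplies a substitute.

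Here the potentials are large, and a loosely analogous role is played by $\nabla Q/Q$. We prove monotonicity properties of this field in §2 and use them to produce the Hardy inequalities that close our integral identities.

Several ideas are borrowed. The fourth-order radial form in §4 is that of [CGNT, K], and iterated factorizations of such forms appear in [Ma, K]. Inequality (5.1) is of Brascamp–Lieb type [BL]. Positivity of Pohozaev functions is a standard tool in uniqueness proofs [SW].

## 2. Estimates for the ground state

We use the standard facts that $Q$ is smooth, $Q(0)>1$, and $Q'<0$ for $r=|x|>0$. At infinity, $Q\sim Cr^{-(d-1)/2}e^{-r}$ and $Q'/Q\to-1$. Put
$$m=\frac2{p-1},\qquad \epsilon=\frac d2-m,\qquad \nu=\frac{d-2}2=m+\epsilon-1 .$$
Condition (1.1) means $0\le\epsilon<1$.

Let $t=\log r$. A dot or $\partial$ denotes $d/dt$, and unmarked integrals are over $t\in\mathbb R$. We normalize the measure of the unit sphere to $1$. Define
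$$\rho=r^2,\qquad \phi=r^\nu Q,\qquad \sigma=-\frac{rQ'}Q,\qquad b=\sigma-\frac d2,\qquad D=\dot\sigma,$$
$$A=\frac{\rho\,Q^{p-1}}{m+1},\qquad w=(p-1)\rho\, Q^{p-1}=\frac{2(m+1)}mA,\qquad P=D-A .$$
The equation for $Q$ becomes
$$\rho=\sigma(\sigma-2\nu)+mA-P. \tag{2.1}$$
Differentiation gives
$$\dot A=2\Big(1-\frac\sigma m\Big)A,\qquad \dot P=2(\sigma-\nu)P+2(1-\epsilon)A-2\rho, \tag{2.2}$$
$$\partial(\phi^2\rho)=-2b\phi^2\rho,\qquad \partial(\phi^2w)=-2\Big(b+\frac\sigma m\Big)\phi^2w,\qquad \partial(\phi^2D)=-\phi^2\big(2\rho+(\sigma-m)w\big). \tag{2.3}$$

Finally set
$$j=\frac P\sigma,\qquad \alpha=\frac A\sigma,\qquad c=2-j-\alpha,\qquad z=\frac\sigma m-2+\alpha .$$
Then $A=m\alpha(2-\alpha+z)$, and (2.1)–(2.2) yield the autonomous system
$$\dot\sigma=\sigma(j+\alpha),\qquad \dot\alpha=\alpha\Big(c-\frac{2\sigma}m\Big),\qquad \partial j=(j+2\nu)c-2\sigma(1-j). \tag{2.4}$$
We need the constants
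$$j_0=\frac{2(1-\epsilon)}{2m+1}\in(0,1),\qquad A_*=m\Big(1-\frac{j_0}2\Big)=\frac{m(2m+\epsilon)}{2m+1}<m .$$
Note that $j>j_0$ is equivalent to $j+2\nu>2m(1-j)$.

**Lemma 3.** *For all $t$:*

- (a) *$0<j<1$ and $\partial j\ge0$.*
- (b) *$0<c<\sigma/m$ and $j>j_0$. In particular $z>-j$.*
- (c) *$\alpha z\le j/4$.*
- (d) *$A\le A_*k^2\operatorname{sech}^2(k(t-t_0))$, for some fixed $k\in(0,1]$ and $t_0\in\mathbb R$.*

*Proof.* (a) The second equation in (2.2) is the local Pohozaev identity
$$\partial(\phi^2P)=2\phi^2\rho\Big(\frac{1-\epsilon}{m+1}Q^{p-1}-1\Big).$$
The bracket is strictly decreasing, and $\phi^2P\to0$ at both ends. Hence $P>0$.

Integrating this identity from $+\infty$ gives $P\sim r$, so $j(+\infty)=1$. At the origin, $\sigma=d^{-1}(Q(0)^{p-1}-1)\rho+O(\rho^2)$. Thus $c(-\infty)=0$ and $\alpha(-\infty)>d/(m+1)\ge1$, so $j(-\infty)<1$.

Differentiating (2.4),
$$\partial^2j=(c-j-\alpha-2\nu+2\sigma)\,\partial j+2\sigma B,\qquad B=\frac{2m+1}m\,\alpha(j-j_0)-j(1-j). \tag{2.5}$$
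If $j\ge1$ somewhere, then $j$ has an interior maximum with $j\ge1$. There $B>0$, contradicting (2.5). So $j<1$.

Suppose $(t_1,t_2)$ is a maximal interval on which $\partial j<0$. Then $t_2<\infty$, since $j<j(+\infty)$. At $t_2$ we have $\partial j=0$ and $\partial^2j\ge0$. Hence $B(t_2)\ge0$, and so $j>j_0$ on $(t_1,t_2]$.

On $(t_1,t_2)$ it follows that
$$(j+2\nu)c<2\sigma(1-j)<(j+2\nu)\sigma/m,$$
so $\dot\alpha<0$. The function $(j-j_0)/(j(1-j))$ is increasing in $j\in(j_0,1)$. Therefore $B/(j(1-j))$ is strictly decreasing in $t$, and $B>0$ on $(t_1,t_2)$.

Let $I>0$ be an integrating factor for (2.5), so that $\partial(I\,\partial j)=2I\sigma B$. The product $I\,\partial j$ vanishes at $t_1$. This also holds if $t_1=-\infty$, because the coefficient of $\partial j$ in (2.5) tends to $-d$ and $\partial j$ stays bounded. Hence $\partial j>0$ on $(t_1,t_2)$, a contradiction.

(b) By (a) and (2.4), $c>0$. The function $q=\sigma-mc=m(z+j)$ vanishes at $-\infty$ and satisfies
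$$\dot q+\alpha q=\sigma j+m\,\partial j>0.$$
So $q>0$. Then $(j+2\nu)\sigma/m>(j+2\nu)c\ge2\sigma(1-j)$, which says $j>j_0$.

(c) From (2.4), $\partial(\alpha z)=2\alpha\big(j(1-\alpha)-z-z^2\big)$. Hence $\partial(\rho\alpha z)\le\rho j/2$. Integrate from $-\infty$ and use the monotonicity of $j$.

(d) Put $F=A/A_*$ and $\tau=\sigma/m-1$. Since $j/\alpha>j_0/(2-j_0)$,
$$\dot F=-2\tau F,\qquad \dot\tau=\frac Am\Big(1+\frac j\alpha\Big)>F .$$
Let $t_0$ be the zero of $\tau$. The function $\tau^2+F$ has derivative $2\tau(\dot\tau-F)$. It is therefore minimal at $t_0$, and it tends to $1$ at $-\infty$. Thus
$$k^2:=F(t_0)=\max F\le1,\qquad |\dot F|\ge2F\sqrt{k^2-F}.$$
Writing $F=k^2\operatorname{sech}^2s$ with $s\ge0$, we get $|\dot s|\ge k$ for $t\ne t_0$. So $s\ge k|t-t_0|$. ∎

In particular, $\sigma$ and $P=j\sigma$ are increasing.

## 3. Non-radial modes and the scalar operators

We may take $u,v$ in (1.2) real and project them onto a normalized spherical harmonic $H$ of degree $\ell$. Let $\mathcal X_\ell$ be the space of smooth functions $f(r)H$ such that, for some constant $C$, the function $f-Cr^{2-d-\ell}$ and its derivative decay exponentially.

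By (1.2), $(-\Delta+1\mp\lambda)(u\pm v)$ decays exponentially. Variation of constants, with the condition at infinity, shows that $u,v\in\mathcal X_\ell$ with the same constant $C$. This constant is zero if $\lambda<1$. Components of eigenfunctions and resonance functions of $L_\pm$ at energies at most $1$ likewise lie in $\mathcal X_\ell$. Green's formula on $\mathcal X_\ell$ has no boundary term at infinity.

Define
$$B_-[f]=\int_{\mathbb R^d}\big(|\nabla f|^2-Q^{p-1}f^2\big)dx,\qquad B_+[f]=\int_{\mathbb R^d}\big(|\nabla f|^2-pQ^{p-1}f^2\big)dx .$$

**Lemma 4.** *$B_-$ is positive definite on a subspace of $\mathcal X_\ell$ of codimension at most $(1-\ell)_+$. The same holds for $B_+$ with $(2-\ell)_+$.*

*Proof.* Let $n$ be the asserted codimension, and put $J=\nu+\ell$, $N=J+n$ and $\chi=r^\nu f(r)$. Then
$$B_\pm=\int\dot\chi^2+(J^2-V_\pm)\chi^2,\qquad V_-=(m+1)A,\qquad V_+=\frac{(m+1)(m+2)}mA .$$
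Since $\epsilon\ge0$, we have $N\ge m$ for $B_-$ and $N\ge m+1$ for $B_+$. In both cases Lemma 3(d) gives
$$V_\pm<N(N+1)k^2\operatorname{sech}^2(k(t-t_0)).$$

The negative spectrum of the Pöschl–Teller operator $-\partial^2-N(N+1)k^2\operatorname{sech}^2(kt)$ consists of the simple eigenvalues $-k^2(N-i)^2$, for integers $0\le i<N$ [Fl, Problem 39]. At most $n$ of them lie below $-J^2$. Hence $B_\pm>0$ for every nonzero $\chi$ orthogonal to the corresponding translated eigenfunctions.

When $J=0$, the function $\chi$ is only bounded, with $\dot\chi\in L^2$. The conclusion then follows by cutting off at $|t|\sim T\to\infty$, since those eigenfunctions decay exponentially. ∎

**Proof of Theorem 2.** The form $B_\pm$ is nonpositive on the span of the eigenfunctions and resonance functions of $L_\pm$ at energies at most $1$. For $L_-$, the function $Q$ uses up the one dimension allowed by Lemma 4. For $L_+$, the function $Q'H$ does so when $\ell=1$. When $\ell=0$, one of the two allowed dimensions is used by a negative eigenvalue, which exists because $\langle L_+Q,Q\rangle<0$. ∎

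**Proof of Theorem 1 for $\ell\ge1$.** Let $u_0=Q'H$ if $\ell=1$, and $u_0=0$ otherwise. Since $L_+u_0=0$, we have $\langle v,u_0\rangle=0$. For $f=s_1u+s_2u_0$ and $g=s_1v$, system (1.2) therefore gives
$$B_+[f]+B_-[g]+\int_{\mathbb R^d}(f^2+g^2-2\lambda fg)\,dx=0 .$$
If $\ell\ge2$, take $(s_1,s_2)=(1,0)$. If $\ell=1$, choose $(s_1,s_2)\neq(0,0)$ so that $f$ lies in the subspace of Lemma 4.

All three terms are then nonnegative, so $f=g=0$. This forces $s_1\ne0$, hence $v=0$ and $u=\lambda^{-1}L_-v=0$. ∎

## 4. Radial modes: reduction to a coercivity estimate

For a smooth radial function $\eta$ on $\mathbb R^d$, put
$$u_\eta=-Q^{-1}\operatorname{div}(Q^2\eta\, x)=Qa,\qquad a=-\dot\eta+2b\eta .$$
Call $\eta$ a *test function* if it also has compact support in $\mathbb R^d$. Define
$$E[\eta]=\langle L_+u_\eta,u_\eta\rangle=\int\phi^2(\dot a^2-wa^2),\qquad M[\eta]=\int\phi^2\rho^2\eta^2 .$$
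At $t=-\infty$, the functions $\dot\eta$, $\ddot\eta$, $\sigma$, $D$ and $w$ are $O(\rho)$. Thus the integrations by parts below produce no boundary terms there.

**Lemma 5.** *Let $X=b-1$, $S=X^2+5P+(3-\frac2m)A$ and $y=\phi\dot\eta$. For every test function,*
$$E[\eta]=\int(\dot y^2+Sy^2)-\frac{4\epsilon}m\int\phi^2\sigma w\,\eta^2 . \tag{4.1}$$

*Proof.* Since $\phi\dot a=-(\dot y-Xy)+2\phi D\eta$,
$$E=\int\big[(\dot y-Xy)^2-wy^2\big]+\int\phi^2\big[-4D\eta\ddot\eta+(8bD+4bw)\eta\dot\eta+4(D^2-b^2w)\eta^2\big].$$
The first integral equals $\int\dot y^2+(X^2+D-w)y^2$. By (2.3), the second equals
$$\int4Dy^2+\int\phi^2\big[(8bD-8\rho-4\epsilon w)\eta\dot\eta+4(D^2-b^2w)\eta^2\big].$$
Again by (2.3),
$$\tfrac12\partial\big[\phi^2(8bD-8\rho-4\epsilon w)\big]=\phi^2\big[4(D^2-b^2w)+4\epsilon\sigma w/m\big].$$
Integrate by parts, and note that $X^2+5D-w=S$. ∎

The main estimate is the following. It is proved in §§5–6.

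**Proposition 6.** *There are an interval $I$, a functional $\Lambda$, and continuous functions $g_0>0$ and $g_1$ on $I$ such that*
$$E[\eta]-M[\eta]\ge\int_Ig_0\,(\dot\eta+g_1\eta)^2$$
*for all test functions with $\Lambda\eta=0$. Either $I=\mathbb R$ and $\Lambda\eta=\int\phi^2\sigma w\eta$, or $I=(-\infty,t_*]$ and $\Lambda\eta=\eta(t_*)$ for some $t_*$.*

**Proof of Theorem 1 for $\ell=0$.** Put $\eta=(v/Q)'/(\lambda r)$. Then $u_\eta=\lambda^{-1}L_-v=u$. For every test function $\tilde\eta$, the associated bilinear forms satisfy
$$E(\eta,\tilde\eta)=\lambda\langle v,u_{\tilde\eta}\rangle=\lambda^2M(\eta,\tilde\eta). \tag{4.2}$$
Let $\zeta=rQ\eta=\lambda^{-1}(v'+\sigma v/r)$. By §3 and the relation $u=-\zeta'+(\sigma-d+1)\zeta/r$, the functions $u,u',\zeta,\zeta'$ are $O(r^{2-d})$ at infinity.

Take $\psi_n=\psi(n^{-1}\log r)$, where $\psi$ is smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Then $u_{\psi_n\eta}=\psi_nu-\psi_n'\zeta$.

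In the expansion of $E[\psi_n\eta]$, the terms with two differentiated cutoffs are bounded by $Cn^{-2}\int_{e^n}^{e^{2n}}r^{1-d}dr=o(1)$. Hence
$$E[\psi_n\eta]=\lambda\langle v,\psi_n^2u-2\psi_n\psi_n'\zeta\rangle+o(1)=\lambda\langle v,u_{\psi_n^2\eta}\rangle+o(1)=\lambda^2M[\psi_n\eta]+o(1).$$

Let $C_n=\Lambda(\psi_n\eta)/\Lambda\psi_n$, which converges to $C=\Lambda\eta/\Lambda1$. By the last display, (4.2) and (4.1),
$$(E-\lambda^2M)[\psi_n(\eta-C_n)]\longrightarrow-C^2\Big(\frac{4\epsilon}m\int\phi^2\sigma w+\lambda^2M[1]\Big).$$
The bracket is positive because $\epsilon\ge0$. Since $\lambda\le1$, Proposition 6 and Fatou's lemma give $C=0$ and $\dot\eta+g_1\eta=0$ on $I$.

So $\eta$ either vanishes identically on $I$ or has one strict sign there. Since $\Lambda\eta=0$, it vanishes. Then $u=0$ and $v=\lambda^{-1}L_+u=0$ on $I$, and hence everywhere by ODE uniqueness. ∎

All Hardy inequalities below come from one multiplier identity.

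**Lemma 7.** *Let $\omega>0$, $\mu\ge0$, $\varphi$ and $h$ be smooth on a closed half-line with endpoint $t_*$. Suppose that $h(t_*)=\varphi(t_*)=0$, that $\varphi$ has the sign of $t-t_*$, and that*
$$K:=\dot\varphi-2\frac{\dot\omega}\omega\varphi-\mu\varphi^2>0 .$$
*Then $\int\mu\omega^2h^2\le\int\omega^2\dot h^2/K$ on that half-line.*

*Proof.* We have
$$\partial\Big(\frac{\omega^2h^2}\varphi\Big)=\omega^2\Big(\frac{2h\dot h}\varphi-\frac{Kh^2}{\varphi^2}-\mu h^2\Big)\le\omega^2\Big(\frac{\dot h^2}K-\mu h^2\Big).$$
Integrate over a bounded interval with endpoint $t_*$. The boundary term at $t_*$ vanishes, since $\dot\varphi(t_*)>0$. The other boundary term contributes a nonnegative amount to the left side. ∎

We prove Proposition 6 in five cases, which together cover (1.1).

| Case | Parameters |
|---|---|
| 1 | $d=2,3$; or $d=4$ and $m\le7/4$ |
| 2 | $d\ge5$ and $\epsilon\ge m/5$ |
| 3 | $d=4$ and $m\ge7/4$ |
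| 4 | $d\ge5$, $\epsilon\le m/5$ and $m<10/3$ |
| 5 | $\epsilon\le m/5$ and $m\ge10/3$ |

## 5. Proof of Proposition 6 in Cases 1–4

Here $I=\mathbb R$ and $\Lambda\eta=\int\phi^2\sigma w\eta$.

### 5.1. Reduction to a second-order form

Let $\eta$ be a test function with $\Lambda\eta=0$. We have $\partial(\phi^2\rho\eta)=-\phi^2\rho a$ and $\partial(w/\rho)=-(2\sigma/m)w/\rho$. Hence
$$\int\phi^2\rho a=0,\qquad \int\phi^2wa=-\frac2m\Lambda\eta=0 .$$
So $Z=\phi^{-2}\int_{-\infty}^t\phi^2wa$ vanishes for large $t$, and it is $O(\rho)$ at $-\infty$. Integrating $0=\int(\rho/w)\,\partial(\phi^2Z)$ by parts gives $\int\phi^2\rho Z/\alpha=0$.

Put
$$k=\sigma-m+\frac{2\rho}w,\qquad U=\frac{m+1}4A(j+\alpha).$$
Then $\partial(\phi^2D)=-\phi^2wk$ and $\dot k/D=1+\rho/(2U)$. Consequently
$$\partial\Big(\frac{\phi^2kZ^2}D\Big)=\phi^2\Big[w\Big(a+\frac{kZ}D\Big)^2-wa^2+\Big(1+\frac\rho{2U}\Big)Z^2\Big].$$
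Integration gives
$$\int\phi^2wa^2\ge\int\phi^2\Big(1+\frac\rho{2U}\Big)Z^2. \tag{5.1}$$
Also $\int\phi^2wa^2=-\int\phi^2\dot aZ$. Therefore
$$E=\int\phi^2(\dot a^2+2\dot aZ+wa^2)\ge\int\phi^2\Big[(\dot a+Z)^2+\frac{\rho Z^2}{2U}\Big]\ge\int\phi^2\Big[2(\dot a+Z)\rho\eta-\rho^2\eta^2+\frac{\rho Z^2}{2U}\Big].$$
Here $\int\phi^2\rho\,\dot a\eta=\int\phi^2\rho a^2$. In the term $2Z\rho\eta$ we may replace $\eta$ by $\eta-C/\alpha$, for any constant $C$. Completing the square in $Z$ gives
$$\tfrac12(E-M)\ge\int\phi^2\rho\big[a^2-\rho\eta^2-U(\eta-C/\alpha)^2\big].$$

Set $\chi=r\phi\eta$ and $\chi_1=r\phi/\alpha$, so that $r\phi a=-\dot\chi+b\chi$. For any locally Lipschitz $R$ that is bounded at $-\infty$, we obtain
$$\tfrac12(E-M)\ge\int\big[(\dot\chi+R\chi)^2+G_R\chi^2-U(\chi-C\chi_1)^2\big], \tag{5.2}$$
where $G_R=b^2+D-\rho+\dot R-R^2$. By (2.1) and (2.4),
$$G_R=\partial j+(\nu-1+j)^2+(j+2\nu)\alpha-(m-1)A+\dot R-R^2. \tag{5.3}$$

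In Cases 1 and 2 we take $C=0$. It then suffices to find $R$ with $G_R\ge U$.

### 5.2. Case 1

Take $R=-m\alpha/2$. Since $\partial j\ge0$,
$$G_R-U\ge(\nu-1+j)^2+\alpha f_1-Af_2,$$
where
$$f_1=j+2\nu-\frac m2c-\frac{m^2}4\alpha=\frac{m(3\nu+1-m)}{2m+1}+\Big(1+\frac m2\Big)(j-j_0)+\frac{m(2-m)}4\alpha,$$
$$f_2=m-2+\frac{m+1}4(j+\alpha).$$

**Dimension 2**, where $0<m\le1$. Here $f_2=-\frac32(1-m)-\frac{m+1}4c<0$ and $A\ge m\alpha c$, so it suffices to show $f_1-mcf_2\ge0$. Using $j_0\ge2m/3$ and $\alpha\le2-c$,
$$f_1-mcf_2\ge\frac m6+mc\Big(1-\frac{5m}4+\frac{m+1}4c\Big)\ge\frac m6+\frac m4c(c-1)>0 .$$

In dimensions 3 and 4 we have $f_1>0$, so we may assume $f_2>0$.

**Dimension 3**, where $\frac12<m\le\frac32$. Here $j_0\le\frac12$ and $A_*\le\frac98$. With $h=(j-\frac12)_+$,
$$f_1\ge\tfrac38+\tfrac54h+\tfrac3{16}\alpha,\qquad f_2\le\tfrac58(h+\alpha)-\tfrac3{16}.$$
Therefore, with $s=h+\alpha/2$,
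$$G_R-U\ge h^2+\tfrac54h\alpha+\tfrac3{16}\alpha^2-\tfrac{45}{64}h-\tfrac{21}{64}\alpha+\tfrac{27}{128}\ge\tfrac34(s^2-s)+\tfrac{27}{128}>0 .$$

**Dimension 4**, where $1<m\le\frac74$. Here $A_*<\frac32$, $f_1\ge\frac78+\frac7{64}\alpha$ and $f_2\le\frac{11}{16}(j+\alpha)-\frac14$. Therefore
$$G_R-U\ge j^2-\tfrac{33}{32}j+\tfrac7{64}\alpha^2-\tfrac5{32}\alpha+\tfrac38\ge\tfrac38-\big(\tfrac{33}{64}\big)^2-\tfrac{25}{448}>0 .$$

### 5.3. Case 2

Take $R=\nu-1-(m-1)\alpha$. Substituting $A=m\alpha(2-\alpha+z)$ in (5.3) gives
$$G_R=\partial j+j(d-4+j+m\alpha)+2m\epsilon\alpha-(m-1)(m-2)\alpha z. \tag{5.4}$$
In this case $\frac32<m<5$ and $d\ge12m/5$. Moreover $8\epsilon\ge m+1$. This follows from $\epsilon\ge m/5$ if $m\ge\frac53$, and from $\epsilon\ge\frac52-m$ otherwise.

By Lemma 3, $A\le m$ and $A\le m(2\alpha+j/4)$. Thus
$$U=\frac{m+1}4A\alpha+j\Big(\frac{m-1}4A+\frac A2\Big)\le2m\epsilon\alpha+j\Big(\frac{m(m-1)}4+m\alpha+j\Big),$$
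and so
$$G_R-U\ge j\Big(d-4-\frac{m(m-1)}4\Big)-(m-1)(m-2)\alpha z .$$
If $m\le2$, then $\alpha z\ge-2j$ shows that the right side is at least $j/2-j/2=0$. If $m\ge2$, then Lemma 3(c) shows that it is at least
$$j\Big(\frac{12m}5-4-\frac{(m-1)^2}2\Big)=\frac j{10}(5-m)(5m-9)\ge0 .$$

### 5.4. A Hardy inequality for Cases 3 and 4

Now $m>1$ and $\nu\ge1$. Put
$$R_1=-\frac{\dot\chi_1}{\chi_1}=b+c-\frac{2\sigma}m,\qquad Y=\Big(1-\frac1m\Big)\sigma-\nu-\alpha,\qquad N=j(\nu+\alpha-Y)+cY^2 .$$
Since $c<\sigma/m$,
$$\dot Y\ge A+\Big(1-\frac1m\Big)P=A+j(Y+\nu+\alpha)>0.$$
So $Y$ has exactly one zero.

Also $N>0$. This is clear if $Y\le\nu+\alpha$. Otherwise $\sigma>2m$, because $\nu\ge m-1$. Then $\alpha<\frac12<c$, and $N>j(1-Y+Y^2/2)>0$.

Apply Lemma 7 on both sides of the zero of $Y$, with
$$\omega^2=A\chi_1^2,\qquad \mu=j+\alpha,\qquad \varphi=Y,\qquad h=\chi/\chi_1-C_0,$$
where $C_0$ is chosen so that $h$ vanishes at that zero. We have $-\dot\omega/\omega=Y-j$, and hence $K\ge A+N$. Thus
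$$\int A(j+\alpha)(\chi-C_0\chi_1)^2\le\int\frac A{A+N}(\dot\chi+R_1\chi)^2 .$$

Let $\kappa=\min(1,\frac{m+1}4)$ and $\theta=\kappa A/(A+N)<1$. Take $C=4\kappa C_0/(m+1)$ in (5.2). By convexity of the square,
$$\int U(\chi-C\chi_1)^2\le\int\Big[\theta(\dot\chi+R_1\chi)^2+\frac{(m-3)_+}4A(j+\alpha)\chi^2\Big].$$
With $R_2=(R-\theta R_1)/(1-\theta)$,
$$(\dot\chi+R\chi)^2-\theta(\dot\chi+R_1\chi)^2=(1-\theta)(\dot\chi+R_2\chi)^2-\frac\theta{1-\theta}(R-R_1)^2\chi^2 .$$
So Proposition 6 follows once we find $R$ such that, almost everywhere,
$$G_R\ge\frac{(m-3)_+}4A(j+\alpha)+\frac{\kappa A(R-R_1)^2}{(1-\kappa)A+N}. \tag{5.5}$$

### 5.5. Case 3

Here $\nu=1$, $\frac74\le m\le2$, $\kappa\le\frac34$, $j_0\ge\frac13$ and $A_*\le\frac85$. Take $R=-j-\alpha$ and put $\gamma=2/m-1$. Then $G_R=4\kappa\gamma A$ and $R-R_1=\gamma\sigma$. So (5.5) holds if $N\ge(\gamma\sigma^2-A)/4$.

Let $s=(1-1/m)\sigma=1+Y+\alpha$. Then $\gamma\sigma^2/4\le s^2/5$ and $\sigma\ge2s$. Hence
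$$\frac{\gamma\sigma^2-A}4\le\frac{s^2-2\alpha s}5\le\frac{(1+Y)_+^2}5 .$$
If $Y\le0$, then $N\ge j>\frac13$, which suffices.

If $Y>0$, then $\alpha=A/\sigma\le\frac4{5(1+Y)}$, and
$$N=j(1-Y-Y^2)+2Y^2-\alpha(Y^2-j).$$
This expression is affine in $j$, so it is enough to check $j=\frac13$ and $j=1$. At these two values, $N-(1+Y)^2/5$ is at least
$$\tfrac1{15}\big[22Y^2-11Y+2-12(Y-\tfrac12)_+\big]\qquad\text{and}\qquad\tfrac15\big[4Y^2-7Y+4-4(Y-1)_+\big],$$
respectively. Both are positive, because the four quadratics
$$22Y^2-11Y+2,\qquad 22Y^2-23Y+8,\qquad 4Y^2-7Y+4,\qquad 4Y^2-11Y+8$$
have negative discriminant.

### 5.6. Case 4

Here $2<m<\frac{10}3$ and $\nu\ge\frac32$. If $m>3$, then $d=7$ and $\epsilon>\frac16$. Put
$$R_0=m-2-\epsilon-(m-1)\alpha,\qquad \delta=R_0-R_1=j-(m-2)z,\qquad R=\min(R_0,R_1).$$
Substitution in (5.3), using (2.4), gives
$$G_{R_1}=\Big(1-\frac2m\Big)\sigma\,(2j+2\epsilon+\delta),$$
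$$G_{R_0}=\partial j+j(d-4+j+m\alpha)+2\epsilon(m-2)(2-\alpha)-(m-1)(m-2)\alpha z .$$

**On the set $\delta\ge0$** we have $R=R_1$, and (5.5) is immediate for $m\le3$. For $m>3$, use $\alpha(j+\alpha)\le2(2-j)$ and $\frac{m(m-3)}{4(m-2)}\le\frac5{24}$. It then suffices that $j+\epsilon\ge\frac5{24}(2-j)$, that is, $29j+24\epsilon\ge10$. This follows from $j>\frac6{23}(1-\epsilon)$ and $\epsilon>\frac16$.

**On the set $\delta<0$** we have $R=R_0$ and $z>j/(m-2)$. Lemma 3(c) gives $\alpha<\frac{m-2}4<\frac13$, so $c>\frac23$. Therefore
$$N\ge\tfrac12Y^2+\big(\tfrac16Y^2-jY+\tfrac32j\big)\ge\tfrac12Y^2 .$$
Moreover,
$$Y=(m-1)z+m-1-\epsilon-m\alpha\ge(m-1)z+\tfrac{13}{10}m-1-\tfrac14m^2\ge(m-1)z+\tfrac12 .$$
It follows that
$$Y^2\ge(m-\tfrac54)z(z+2)+\big((m-\tfrac32)z-\tfrac12\big)^2\ge(m-\tfrac54)z(z+2).$$
On the other hand,
$$A\delta^2\le m\alpha(z+2)(m-2)^2z^2\le\tfrac14m(m-2)^2j\,z(z+2).$$
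Since $\frac{m(m-2)}{2m-5/2}+\frac{m-1}4\le\frac{16}{15}+\frac7{12}<2$, we conclude that
$$\frac{A\delta^2}N+(m-1)(m-2)\alpha z\le2(m-2)j\le(d-4)j .$$
This accounts for the last term in (5.5).

The other term in (5.5) occurs only for $m>3$. It is then at most $\frac1{12}\cdot\frac{10}3\cdot\frac43=\frac{10}{27}$, while $2\epsilon(m-2)(2-\alpha)\ge\frac59$. So (5.5) holds.

## 6. Proof of Proposition 6 in Case 5

Let $\xi=\sigma-m-1=X+\epsilon$, let $t_*$ be its zero, and let $\Lambda\eta=\eta(t_*)$. Suppose $\Lambda\eta=0$. We use (4.1) and apply Lemma 7 twice, with $\mu=1$ and $h=\eta$.

First take $\omega=\phi\rho$, so that $-\dot\omega/\omega=X$. Choose $\varphi=2\xi$ for $t\le t_*$ and $\varphi=\xi$ for $t\ge t_*$. The resulting function $K$ is
$$K_1=2D-4\epsilon\xi\ge2D\quad(t\le t_*),\qquad K_1=D+X^2-\epsilon^2\quad(t\ge t_*).$$

Next take $\omega^2=\phi^2\sigma w$, so that $-\dot\omega/\omega=X+c/2+\sigma/m$. Choose $\varphi=\theta\xi$, with $\theta=\frac54$ on the left and $\theta=2$ on the right. By Lemma 3(b), $D+c\xi=2\sigma-(m+1)c\ge(1-1/m)\sigma$. So the resulting function $K$ satisfies
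$$K_2\ge\theta\Big[\Big(1-\frac1m\Big)\sigma+2\xi\Big(\frac\sigma m-\epsilon\Big)+(2-\theta)\xi^2\Big].$$

We check below that $K_1,K_2>0$. Lemmas 5 and 7 then give
$$E-M\ge\int\big[\dot y^2+(S-W_1-W_2)y^2\big],\qquad W_1=\frac{\rho^2}{K_1},\qquad W_2=\frac{8\epsilon(m+1)\sigma A}{m^2K_2}. \tag{6.1}$$

### 6.1. The half-line $t\le t_*$

Here $\sigma-\nu\le2$. Since $\dot P\ge0$, (2.2) gives $\rho\le2P+A$. Thus $\rho^2\le D(4P+A)$, and $W_1\le2P+A/2$.

Since $\sigma\le m+1$,
$$\Big(\frac\sigma m-\epsilon\Big)_+^2\le\frac\sigma{m+1}\Big(1+\frac1m-\epsilon\Big)^2 .$$
Completing the square in $\xi$ and using $m\ge\frac{10}3$, we get
$$K_2\ge\sigma f(\epsilon),\qquad f(\epsilon)=\tfrac78-\tfrac5{13}\big(\tfrac{13}{10}-\epsilon\big)^2 .$$
The function $f$ is positive, increasing and concave on $[0,1]$, and $f(\frac23)>\frac{18}{25}$. So $f(\epsilon)\ge\frac{18}{25}\min(1,\frac32\epsilon)$.

The hypotheses of Case 5 give $8\epsilon(m+1)/m^2\le\frac{52}{25}\min(1,\frac32\epsilon)$. Hence $W_2\le\frac{26}9A$.

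Expanding $\int_{-\infty}^{t_*}(\dot y+\xi y)^2\ge0$ gives $\int_{-\infty}^{t_*}\dot y^2\ge\int_{-\infty}^{t_*}(D-\xi^2)y^2$. Since $\xi^2\le X^2$ on this half-line,
$$S+D-\xi^2-W_1-W_2\ge4P+\big(\tfrac{17}5-\tfrac12-\tfrac{26}9\big)A\ge4P .$$
So this half-line contributes at least $\int_{-\infty}^{t_*}4P\phi^2\dot\eta^2$ to (6.1). It remains to show that the other half-line contributes a nonnegative amount.

### 6.2. The half-line $t\ge t_*$

Here $K_2\ge2(1-1/m)\sigma$, so
$$W_2\le\frac{4\epsilon(m+1)}{m(m-1)}A\le\tfrac{12}5\epsilon A.$$
Since $3-2/m\ge\frac{12}5$, it suffices to prove that $K_1>0$ and
$$\rho^2\le K_1\big(X^2+5P+\tfrac{12}5(1-\epsilon)A\big). \tag{6.2}$$
Put
$$s=\sigma-\nu=X+2>0,\qquad n=\sqrt{\nu(\nu-A)_+},\qquad \beta=\epsilon(\epsilon-A)_+ .$$
Then
$$\rho=s^2-P-\nu^2+mA,\qquad K_1\ge(X^2+P-\beta)+(1-\epsilon)A. \tag{6.3}$$

**Step 1. If $\beta>0$, then $X\ge\sqrt\beta$ and $n\ge2+\sqrt\beta$.**

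For $0\le A\le\epsilon$ we claim that $\sqrt{\nu^2-mA}\ge2+\epsilon-A/2$. By concavity it is enough to check the endpoints. At $A=0$ the claim says $m\ge3$. At $A=\epsilon$,
$$\nu^2-m\epsilon=(m-1)^2+(m-2)\epsilon+\epsilon^2\ge(2+\epsilon/2)^2 .$$
Now $\epsilon-A/2\ge\sqrt\beta$. Both $n$ and $s$ are at least $\sqrt{\nu^2-mA}$, the first because $\nu<m$ and the second because $\rho>0$. This proves Step 1.

In particular, $X^2\ge\beta$ and $K_1>0$ on the whole half-line.

**Step 2. We have**
$$s^2-n^2-P\le\sqrt{(X^2+P-\beta)(X^2+5P)}. \tag{6.4}$$

We may assume $s>n$. The function
$$F(x)=2(s+1)x-\frac{x^2}{s+n}-2(s^2-n^2)$$
is increasing on $[0,s]$ and has a zero $P_0\in(0,s)$. We claim that $P\ge P_0$.

This is clear if $P>s$. If $P\le s$, then $\sigma\le s+n+A$ gives $D/\sigma\ge P/(s+n)$. By Lemma 3(a) and (2.4),
$$0\le\sigma\,\partial j=2(s+1)P-\frac{PD}\sigma-2s^2+2\nu(\nu-A)\le F(P),$$
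which proves the claim. By monotonicity in $P$, it now suffices to prove (6.4) with $P_0$ in place of $P$.

Put $J=P_0/(s+n)\in(0,1)$, $\rho_0=s^2-n^2-P_0$ and $e=X^2+3P_0-\rho_0$. The equation $F(P_0)=0$ reads $2(s-n)=2(s+1)J-J^2$. It implies
$$\rho_0=\frac{P_0(s+n)}{2-J},\qquad P_0^2=\rho_0J(2-J),\qquad e=(n-2)^2+4J(n-1)+2J^2 .$$
Since $(X^2+P_0)(X^2+5P_0)=(\rho_0+e)^2-4P_0^2$, we obtain
$$(X^2+P_0-\beta)(X^2+5P_0)-\rho_0^2=e^2+2\rho_0(n-2+2J)^2-\beta(e+\rho_0+2P_0).$$
The right side is nonnegative if $\beta=0$. If $\beta>0$, Step 1 gives $e\ge\beta$, $(n-2+2J)^2\ge\beta$ and $\rho_0\ge2P_0$, so it is again nonnegative. This proves (6.4).

**Step 3. Proof of (6.2).**

By (6.3), the difference $\rho-(s^2-n^2-P)$ equals $(1-\epsilon)A$ when $A\le\nu$. When $A>\nu$, it equals $mA-\nu^2\le(m-\nu^2/A_*)A$. Since $\epsilon\le m/5$,
$$m-\frac{\nu^2}{A_*}=(1-\epsilon)\Big(\frac32+\frac{m\epsilon-2(1-\epsilon)}{2m(2m+\epsilon)}\Big)\le\frac{17}{11}(1-\epsilon)\le\sqrt{\tfrac{12}5}\,(1-\epsilon).$$
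In both cases, (6.4) gives
$$\rho\le\sqrt{(X^2+P-\beta)(X^2+5P)}+\sqrt{\tfrac{12}5}\,(1-\epsilon)A .$$
The Cauchy–Schwarz inequality and (6.3) now give (6.2).

This completes the proof of Proposition 6, and with it the proof of Theorem 1. ∎

## References

[AS] R. Asad, G. Simpson, *Embedded eigenvalues and the nonlinear Schrödinger equation*, J. Math. Phys. 52 (2011).

[BL] H. J. Brascamp, E. H. Lieb, *On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation*, J. Funct. Anal. 22 (1976).

[CGNT] S.-M. Chang, S. Gustafson, K. Nakanishi, T.-P. Tsai, *Spectra of linearized operators for NLS solitary waves*, SIAM J. Math. Anal. 39 (2007).

[CGP] C. Collot, P. Germain, E. Pacherie, *Absence of embedded spectrum for nonlinear Schrödinger equations linearized around one dimensional ground states*, arXiv:2503.02957.

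[CHS] O. Costin, M. Huang, W. Schlag, *On the spectral properties of $L_\pm$ in three dimensions*, Nonlinearity 25 (2012).

[DS] L. Demanet, W. Schlag, *Numerical verification of a gap condition for linearized NLS*, Nonlinearity 19 (2006).

[ES] M. B. Erdoğan, W. Schlag, *Dispersive estimates for Schrödinger operators in the presence of a resonance and/or an eigenvalue at zero energy in dimension three: II*, J. Anal. Math. 99 (2006).

[FKV] L. Fanelli, D. Krejčiřík, L. Vega, *Absence of eigenvalues of two-dimensional magnetic Schrödinger operators*, J. Funct. Anal. 275 (2018).

[Fl] S. Flügge, *Practical Quantum Mechanics*, Springer.

[FMR] G. Fibich, F. Merle, P. Raphaël, *Proof of a spectral property related to the singularity formation for the $L^2$ critical nonlinear Schrödinger equation*, Physica D 220 (2006).

[K] T. Kim, *Absence of non-threshold embedded eigenvalues for nonlinear Schrödinger equations*, arXiv:2610.26111.

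[KS] J. Krieger, W. Schlag, *Stable manifolds for all monic supercritical focusing nonlinear Schrödinger equations in one dimension*, J. Amer. Math. Soc. 19 (2006).

[Li] Z. Li, *Mode stability for self-similar blowup of slightly supercritical NLS: II. High-energy spectrum*, arXiv:2507.11259.

[LY] D. Li, K. Yang, *On the gap property of a linearized NLS operator*, arXiv:2110.14393.

[Ma] Y. Martel, *Asymptotic stability of solitary waves for the 1D cubic-quintic Schrödinger equation with no internal mode*, Probab. Math. Phys. 3 (2022).

[MS] J. Marzuola, G. Simpson, *Spectral analysis for matrix Hamiltonian operators*, Nonlinearity 24 (2011).

[Pe] G. Perelman, *On the formation of singularities in solutions of the critical nonlinear Schrödinger equation*, Ann. Henri Poincaré 2 (2001).

[S] W. Schlag, *Stable manifolds for an orbitally unstable nonlinear Schrödinger equation*, Ann. of Math. 169 (2009).

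[SW] N. Shioji, K. Watanabe, *A generalized Pohožaev identity and uniqueness of positive radial solutions of $\Delta u+g(r)u+h(r)u^p=0$*, J. Differential Equations 255 (2013).

[YRZ] K. Yang, S. Roudenko, Y. Zhao, *Blow-up dynamics and spectral property in the $L^2$-critical nonlinear Schrödinger equation in high dimensions*, Nonlinearity 31 (2018).
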